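\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{thm}{Theorem}
\renewcommand{\thethm}{\Alph{thm}}
\newtheorem*{question}{Question}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{CP}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\Orb}{\mathcal{O}}
\newcommand{\bpsi}{\boldsymbol{\psi}}
\newcommand{\bw}{\mathbf{w}}
\DeclareMathOperator{\Jac}{Jac}

\title[The theorems of Milnor and Zdunik type in every dimension]{Eigenvalues along periodic cycles and parabolic orbifolds: Milnor's conjecture and Zdunik's theorem in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

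\begin{document}
\begin{abstract}
We show that the eigenvalues of an endomorphism of $\PP^n$ along its periodic cycles can force it to be post-critically algebraic. If they lie in a number field, or if only their products have bounded degree over $\Q$, then the map is post-critically algebraic with parabolic orbifold. The same conclusion holds if the logarithm of the Jacobian is cohomologous to a constant for the equilibrium measure. This extends to every dimension the theorems of Ji--Xie and Huguin on Milnor's conjecture, and the theorem of Zdunik. We also prove converse statements, and we uniformize these maps by virtually nilpotent groups of polynomial automorphisms of $\C^n$.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
Throughout, $f:\PP^n\to\PP^n$ is a holomorphic endomorphism of degree $d\ge2$ with critical locus $C_f$. It is \emph{post-critically algebraic} (PCA) when
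\[PC(f)=\bigcup_{j\ge1}f^{\circ j}(C_f)\]
is an algebraic set. If $z$ has period $m$, the eigenvalues of $f$ along the cycle of $z$ are those of $D_zf^{\circ m}$. Their product is denoted by
\[\rho(z)=\det D_zf^{\circ m}.\]
We write $\mu$ for the equilibrium measure of $f$ and $\J$ for its support.

Le \cite{Le22} proved that the eigenvalues of a PCA map are repelling along cycles outside $PC(f)$, and that they are zero or repelling along all cycles when $n=2$. He has recently removed the restriction on $n$ \cite{Le26}, and Sun and Zhao have described the Fatou set \cite{SZ}. These results start from the critical orbit. We go in the opposite direction and recover the critical orbit from the eigenvalues. For $n=1$ the following is known.

\begin{theorem}\label{dimone}
For a rational map $f$ of degree $d\ge2$, the following are equivalent.
\begin{itemize}
\item[(a)] The eigenvalues along all cycles lie in a number field.
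\item[(b)] The function $\log|f'|$ is cohomologous to a constant in $L^2(\mu)$.
\item[(c)] The map $f$ is conjugate to $z^{\pm d}$, to a Chebyshev polynomial up to sign, or to a Latt\`es map.
\end{itemize}
\end{theorem}

The implication (b)$\Rightarrow$(c) is due to Zdunik \cite{Zd}. Milnor \cite{Mi} conjectured (a)$\Rightarrow$(c) for eigenvalues that are integers of an imaginary quadratic field. Ji and Xie proved his conjecture \cite{JX}, and Huguin treated all number fields \cite{Hu}. Ji, Xie and Zhang then replaced the eigenvalues by their moduli \cite{JXZ}.

\begin{question}
Does either of the conditions \emph{(a)} and \emph{(b)} force an endomorphism of $\PP^n$ to be PCA? Which maps satisfy them?
\end{question}

The maps in (c) are those whose Thurston orbifold is parabolic, and this notion makes sense for every $n$. For an irreducible hypersurface $D$, let $\deg_Df$ be the local degree of $f$ at a generic point of $D$. We say that $f$ \emph{has a parabolic orbifold} if there is a function $\nu$ from irreducible hypersurfaces to $\{1,2,\dots,\infty\}$, equal to $1$ with finitely many exceptions, such that
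\begin{equation}\label{parabolic}
\nu(f(D))=\deg_Df\cdot\nu(D)\qquad\text{for every }D.
\end{equation}
Such a map is PCA, because $\nu>1$ on every component of $PC(f)$. Examples are power maps, Latt\`es maps, and the extensions to $\PP^n$ of the homogeneous lifts of Latt\`es maps of $\PP^{n-1}$.

\begin{thm}\label{A}
For an endomorphism $f$ of $\PP^n$ of degree $d\ge2$, the following are equivalent.
\begin{itemize}
\item[(a)] The eigenvalues at the periodic points outside some proper algebraic set lie in a number field.
\item[(b)] The numbers $\rho(z)$, for the periodic points $z$ outside some proper algebraic set, have bounded degree over some finitely generated subfield of $\C$.
\item[(c)] The map $f$ is PCA with parabolic orbifold.
\end{itemize}
\end{thm}

If $f$ has algebraic coefficients, it is even enough that the moduli $|\rho(z)|$ have bounded degree for the repelling points in a nonempty open subset of $\J$ (Theorem \ref{main}).

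\begin{thm}\label{B}
For an endomorphism $f$ of $\PP^n$ of degree $d\ge2$, the following are equivalent.
\begin{itemize}
\item[(a)] There is $L\in\mathbb R$ such that $|\rho(z)|=e^{mL}$ for all repelling periodic points $z$ in some nonempty open subset of $\J$, where $m$ is the period of $z$.
\item[(b)] There are $L\in\mathbb R$ and a measurable function $\chi$ such that $\log\Jac f=L+\chi\circ f-\chi$ holds $\mu$-almost everywhere.
\item[(c)] The map $f$ is PCA with parabolic orbifold.
\end{itemize}
\end{thm}

In particular, the variance in the central limit theorem for $\log\Jac f$ \cite{Du,DNS} is positive unless $f$ has a parabolic orbifold. Our last result describes these maps.

\begin{thm}\label{C}
Assume that $f$ has a parabolic orbifold, and let $X$ be the complement of the hypersurfaces with $\nu>1$. There are an integer $m\ge1$, a holomorphic map $P:\C^n\to\PP^n$ and a polynomial automorphism $N$ of $\C^n$ such that $f^{\circ m}\circ P=P\circ N$ and $P:P^{-1}(X)\to X$ is a Galois covering. Its group is virtually nilpotent and consists of polynomial automorphisms of bounded degree. The eigenvalues of $f$ along the cycles in $X$ lie in a number field.
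\end{thm}

We make no claim about the eigenvalues of these maps along cycles outside $X$.

For $n\ge2$, the closest rigidity results we know of characterize Latt\`es maps, by the regularity of the Green current \cite{BL} or by the minimality of the Lyapunov exponents \cite{BDu}. Moraga, Y\'a\~nez and Yeong \cite{MYY} have studied maps satisfying a relation like \eqref{parabolic} by birational methods, and relate them to toric fibrations over abelian varieties. Theorem \ref{C} is an analytic counterpart of their work. The main new statements here are the implications towards (c) in Theorems \ref{A} and \ref{B}.

Our approach has two parts. We first study cycles that follow homoclinic orbits, as was done for $n=1$ in \cite{EvS,JX}. An auxiliary function, of the kind used in transcendence theory, shows that the Jacobians of the local symmetries of a Poincar\'e map satisfy algebraic relations. We then continue these relations up to the post-critical set and compare the ramification along different backward orbits. Such a comparison already occurs in \cite{Zd}. For $n\ge2$ there is a new difficulty: $\J$ may lie in a Levi-flat hypersurface, so a Jacobian of constant modulus on $\J$ is not obviously constant. We overcome it by a reflection argument and a descent on ratios of ramification indices.

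\textbf{Structure of the article:} Section 2 concerns backward orbits and Poincar\'e maps. Section 3 states the main technical theorem and establishes the algebraic relations. Section 4 completes the proof of that theorem. Theorems \ref{A}, \ref{B} and \ref{C} are deduced in Section 5.

\textbf{Notations:}
\begin{itemize}
\item $\omega$ is the Fubini--Study form, and $\Jac f$ is the modulus of the Jacobian determinant of $f$ for this metric.
\item $J\psi=\det D\psi$ for a map $\psi$ between open subsets of $\C^n$, and $\bar\psi(z)=\overline{\psi(\bar z)}$.
\item $\deg_xg$ is the local degree of $g$ at $x$.
\item $F:\C^{n+1}\to\C^{n+1}$ is a homogeneous lift of $f$. A fixed point $z$ of $f^{\circ m}$ lifts to a fixed point $\tilde z\neq0$ of $F^{\circ m}$, and
\begin{equation}\label{lift}
d^m\det D_zf^{\circ m}=\prod_{j=0}^{m-1}\det DF(F^{\circ j}(\tilde z)).
\end{equation}
\end{itemize}

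\section{Backward orbits and Poincar\'e maps}
\subsection{Known results}
We use the following facts. For (a)--(c), see \cite{BD99,BD01} and \cite[Sections 1.3 and 1.4]{DS}; statement (b) is also \cite[Corollary 1.4]{DS10}. Statement (d) is \cite[Theorem 2.1]{Ue}.

\begin{theorem}\label{known}\
\begin{itemize}
\item[(a)] We have $f^*\mu=d^n\mu$ and $\log\Jac f\in L^1(\mu)$. The measure $\mu$ has no mass on pluripolar sets. The repelling periodic points lying in $\J$ are dense in $\J$.
\item[(b)] There is a proper algebraic set $\E=f^{-1}(\E)$ such that $d^{-nj}(f^{\circ j})^*\delta_y\to\mu$ for every $y\notin\E$.
\item[(c)] For every $\varepsilon>0$ there is a proper algebraic set $Z_\varepsilon\supset\E$ with the following property. Every point outside $Z_\varepsilon$ is the center of a ball on which each $f^{\circ j}$ has at least $(1-\varepsilon)d^{nj}$ holomorphic inverse branches.
\item[(d)] Let $\pi$ be a holomorphic map from a complex manifold to $\PP^n$. Every sequence of holomorphic maps $g_j$ with $f^{\circ j}\circ g_j=\pi$ is normal.
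\end{itemize}
\end{theorem}

\subsection{Random backward orbits}
Let $\Orb_y$ be the space of sequences $(x_j)_{j\ge0}$ with $x_0=y$ and $f(x_{j+1})=x_j$. We make it a probability space by choosing each $x_{j+1}$ with probability $d^{-n}\deg_{x_{j+1}}f$.

For a connected open set $U$, let $\G(U)$ be the set of sequences of holomorphic maps $g_j:U\to\PP^n$ with $g_0=\mathrm{Id}$ and $f\circ g_{j+1}=g_j$. Evaluation at $y\in U$ identifies $\G(U)$ with a closed subset of $\Orb_y$. The induced measure is obtained by counting inverse branches, so it does not depend on $y$. If $U$ is contained in a ball as in Theorem \ref{known}(c), then $\G(U)$ has measure at least $1-\varepsilon$.

For $y\notin PC(f)$, let $u_j(y)$ be the expectation of $\|(D_{x_j}f^{\circ j})^{-1}\|^2$ on $\Orb_y$. Then
\begin{equation}\label{area}
\int u_j\,\omega^n\le Cd^{-nj}\int(f^{\circ j})_*\omega\wedge\omega^{n-1}=Cd^{-j}.
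\end{equation}
In particular, $u=\sum_ju_j^{1/2}$ is integrable on $\PP^n$.

\begin{lemma}\label{shrink}
Almost every $(g_j)\in\G(U)$ satisfies $\|Dg_j\|=O(d^{-j/4})$ on compact subsets of $U$.
\end{lemma}
\begin{proof}
By \eqref{area}, the sum $\sum_jd^{j/2}\int_U\|Dg_j\|^2\omega^n$ is almost surely finite. The sequence $(g_j)$ is normal, and its limit maps are then constant. So the image of a given compact set lies in a coordinate ball for large $j$, and the mean value inequality gives the estimate.
\end{proof}

\begin{lemma}\label{typical}
Let $y\notin\E$. Almost every $(x_j)\in\Orb_y$ has the following properties.
\begin{itemize}
\item[(a)] It visits infinitely often every open set that meets $\J$.
\item[(b)] There are $l$, a neighborhood $U$ of $x_l$ and $(g_j)\in\G(U)$ such that $g_j(x_l)=x_{l+j}$ and $\operatorname{diam}g_j(U)\to0$.
\end{itemize}
\end{lemma}
\begin{proof}
Let $U'$ be an open set meeting $\J$. By Theorem \ref{known}(b), a backward orbit of any point outside $\E$ visits $U'$ with probability at least $\mu(U')>0$. L\'evy's zero--one law, applied to a countable basis of open sets, gives (a). Since $\mu(Z_\varepsilon)=0$, the probability that $x_l\in Z_\varepsilon$ tends to $0$. By Theorem \ref{known}(c) and Lemma \ref{shrink}, property (b) has probability at least $1-\varepsilon$, for every $\varepsilon$.
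\end{proof}

By (b), the sequence $\deg_{x_j}f^{\circ j}$ is almost surely eventually constant. We call its final value the \emph{ramification} of the orbit. An \emph{index at $y$} is an integer which is the ramification with positive probability. The indices do not change when $f$ is replaced by an iterate.

Let $D\not\subset\E$ be an irreducible hypersurface. Outside a countable union of proper algebraic subsets, a point $y\in D$ has the following properties:
\begin{itemize}
\item $y\notin\E$;
\item near every $x\in f^{-j}(y)$, the map $f^{\circ j}$ reads $(z_1^e,z_2,\dots,z_n)$ in local coordinates, and $D$ is the zero set of the first coordinate at $y$;
\item for each $j$ and $e$, the number of such $x$ takes its generic value.
\end{itemize}
We call these points \emph{general}. The law of the ramification is the same at all of them, so we may speak of the \emph{indices of $D$}.

\subsection{Poincar\'e maps}\label{setup}
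Fix $\varepsilon\in(0,1)$ and an open set $\Omega$ meeting $\J$. Choose a repelling periodic point $p\in(\Omega\cap\J)\setminus Z_\varepsilon$, and a ball $U\subset\Omega\setminus\E$ around $p$ such that $\G(U)$ has measure at least $1-\varepsilon$. We replace $f$ by an iterate so that $p$ is fixed, and so that its eigenvalues $\lambda_1,\dots,\lambda_n$ and their complex conjugates generate a torsion-free multiplicative group.

By the Poincar\'e--Dulac theorem (see \cite{St}), $f$ is conjugate near $p$ to a triangular polynomial automorphism $N$ with diagonal $\lambda_1,\dots,\lambda_n$. The $i$-th component of $N$ contains only monomials $z^\alpha$ with $\lambda^\alpha=\lambda_i$. The same holds for $N^j$, $j\in\Z$, and each coefficient of its $i$-th component is $\lambda_i^j$ times a polynomial in $j$. The normal form is computed from a finite jet of $f$ by algebraic operations. So if $f$ has algebraic coefficients, we can and do choose $N$ with algebraic coefficients.

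The conjugacy extends to a holomorphic map
\[P:\C^n\to\PP^n\setminus\E,\qquad P(0)=p,\qquad f\circ P=P\circ N.\]
Fix a ball $B$ centered at $0$ on which $P$ is injective and such that $P(B)\Subset U$. Let $P_B^{-1}:P(B)\to B$ be the inverse. Since $P=f^{\circ j}\circ P\circ N^{-j}$, each germ of $P$ is, up to a change of coordinates, a germ of an iterate of $f$ at a point of $P(B)$.

\begin{lemma}\label{dense}
For every $a\in\C^n$, the integer $\deg_aP$ is an index at $P(a)$. Conversely, if $e$ is an index at $y\notin\E$, then $\{a\in P^{-1}(y):\deg_aP=e\}$ is Zariski dense in $\C^n$.
\end{lemma}
\begin{proof}
The first assertion follows from the preceding remark, since $\G(U)$ has positive measure.

For the second, let $Q$ be a nonzero polynomial. The polynomials $Q\circ N^j$ have bounded degree. After normalization, a subsequence converges to some $Q_\infty\neq0$. Choose an open set $B'\Subset B$ such that $\beta=\mu(P(B'))>0$ and $Q_\infty$ has no zero on $\overline{B'}$.

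The events $\{\deg_{x_l}f^{\circ l}=e\}$ converge in measure to the event that the ramification is $e$. Hence there are $l$ and $x\in f^{-l}(y)$ with $\deg_xf^{\circ l}=e$, such that a backward orbit of $x$ has ramification $1$ with probability greater than $1-\beta/2$. By Theorem \ref{known}(b), for every large $j$ there is $b\in B'$ with $f^{\circ j}(P(b))=y$ and $\deg_{P(b)}f^{\circ j}=e$. For large $j$ in the subsequence, $a=N^j(b)$ belongs to our set and $Q(a)\ne0$.
\end{proof}

\section{Periodic cycles near a repelling point}
This section and the next one prove the following result.

\begin{theorem}\label{main}
Let $\Omega$ be an open set meeting $\J$, and let $z$ range over the repelling periodic points in $\Omega\cap\J$. Assume one of the following.
\begin{itemize}
\item[(H1)] There is $L$ such that $|\rho(z)|=e^{mL}$, where $m$ is the period of $z$.
\item[(H2)] The map $f$ has algebraic coefficients, and the numbers $|\rho(z)|$ have bounded degree over $\Q$.
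\end{itemize}
Then $f$ has a parabolic orbifold.
\end{theorem}

Both hypotheses pass to iterates, so we may use the setting of Section \ref{setup}.

\subsection{Strategy of the proof}
Set $\W=\{w\in P^{-1}(p):\deg_wP=1\}$. By Lemma \ref{dense}, it is Zariski dense in $\C^n$. Each $w\in\W$ determines an invertible germ $\psi_w$ with
\[\psi_w(0)=w,\qquad P\circ\psi_w=P.\]
The hypotheses concern moduli, so we work in $\C^{2n}$. Put
\[\bw=(w,\bar w),\qquad \mathbf N=N\times\bar N,\qquad\bpsi_w=\psi_w\times\bar\psi_w,\qquad h_w(z,z')=J\psi_w(z)\,\overline{J\psi_w(\bar z')}.\]

Choose an irreducible component $M$ of the Zariski closure of $\{\bw:w\in\W\}$ whose first projection to $\C^n$ is dominant. The points $\bw\in M$ are Zariski dense in $M$. Hence $M$ is invariant under $(z,z')\mapsto(\bar z',\bar z)$, and its second projection is dominant too. Since $N(\W)\subset\W$, an iterate of $\mathbf N$ maps $M$ onto itself. Therefore $0\in M$.

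\begin{itemize}
\item[Step 1.] We express $|\rho|^2$, for a two-parameter family of cycles, through the functions $h_w$.
\item[Step 2.] We deduce that these functions are algebraic on $M$, with uniformly bounded degree.
\item[Step 3.] We continue them along paths in $M$. If a hypersurface has two indices with ratio $r>1$, this produces a hypersurface with two indices of ratio $1/(2-r)$.
\item[Step 4.] This cannot be repeated forever. So every hypersurface outside $\E$ has a single index, which gives $\nu$.
\end{itemize}

\subsection{Cycles following two homoclinic orbits}
Put $\lambda_{n+i}=\bar\lambda_i$. Let $V$ be the vector space of polynomial self-maps of $\C^{2n}$ whose $i$-th component contains only monomials $z^\alpha$ with $\lambda^\alpha=\lambda_i$. It has finite dimension and is closed under composition. We use the coefficients as coordinates on $V$. The maps
\[t_j=\mathbf N^{-j}\]
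belong to $V$. There is $c\in(0,1]$ such that $\|t_j\|\le e^{-cj}$ for large $j$.

Let $S\subset V$ be the Zariski closure of $\{t_j:j\in\Z\}$. A polynomial evaluated at $t_j$ is an exponential polynomial in $j$. So $\{t_j:j\ge j_0\}$ is Zariski dense in $S$ for every $j_0$. By the torsion-free assumption these exponential polynomials form an integral domain, so $S$ is irreducible.

Fix $a,w\in\W$. By the implicit function theorem, for $(t,t')$ near $0$ in $V^2$ the equation
\[z=\bpsi_a\circ t\circ\bpsi_w\circ t'(z)\]
has a unique solution $z$ near $(a,\bar a)$, which is holomorphic in $(t,t')$. Define the germ
\[\Phi(t,t')=h_a\bigl(t\circ\bpsi_w\circ t'(z)\bigr)\,h_w\bigl(t'(z)\bigr).\]
It satisfies
\begin{equation}\label{Phi0}
\Phi(t,0)=h_w(0)\,h_a(t(\bw)),\qquad h_w(0)\neq0.
\end{equation}

For large $j$ and $l$, the map $\Theta=N^{-l}\circ\psi_a\circ N^{-j}\circ\psi_w$ is a contraction of a fixed small ball around $0$, and $f^{\circ(j+l)}\circ P\circ\Theta=P$. Let $\zeta$ be its fixed point. Then $x=P(\zeta)\in\Omega$ is a repelling fixed point of $f^{\circ(j+l)}$. It lies in $\J$, because it is the limit of the points $P(\Theta^{\circ i}(0))$, which are preimages of $p$. The chain rule gives
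\begin{equation}\label{Phi}
\Phi(t_j,t_l)=\frac{|\lambda_1\cdots\lambda_n|^{2(j+l)}}{|\det D_xf^{\circ(j+l)}|^2}.
\end{equation}

\subsection{Two zero lemmas}
Choose positive integers $k_1,\dots,k_{2n}$ satisfying every linear relation over $\Z$ that the numbers $\log|\lambda_i|$ satisfy. This is possible because these relations define a rational subspace containing a positive vector. For $s\in\C$, put
\[s\cdot z=(s^{k_1}z_1,\dots,s^{k_{2n}}z_{2n}).\]
We let $s$ act on $V$ by $(s\cdot t)(z)=s\cdot t(z)$, and diagonally on $V^2$. A holomorphic germ $\varphi$ at $0\in V^2$ is a sum of polynomials that are homogeneous for this action. We write $\varphi\equiv0$ if all of them vanish on $S^2$. In that case $\varphi$ vanishes on $S^2$ near $0$.

\begin{lemma}\label{zero}
Assume that for each $i\ge0$ we have $\varphi(t_j,t_{j+i})=0$ for all large $j$. Then $\varphi\equiv0$.
\end{lemma}
\begin{proof}
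Give the weight $\log|\lambda_q|$ to the coefficients of the $q$-th components of $t$ and $t'$. Write $\varphi=\sum_\kappa\varphi_\kappa$, where $\varphi_\kappa$ collects the monomials of weight $\kappa$. The weights form a discrete set. Each $\varphi_\kappa$ is a homogeneous polynomial, by the choice of the $k_q$.

Fix $i$. Then $\varphi_\kappa(t_j,t_{j+i})=e^{-\kappa j}p_\kappa(j)$, where $p_\kappa$ is an exponential polynomial whose bases have modulus $1$. The terms of weight greater than $\kappa$ add up to $o(e^{-\kappa j})$. Hence the first nonzero $p_\kappa$ would tend to $0$, which is impossible. So every $\varphi_\kappa$ vanishes at all the points $(t_j,t_{j+i})$. These points are Zariski dense in $S^2$.
\end{proof}

Applied to polynomials, the lemma shows that $S$ is invariant under the action of $s$.

\begin{lemma}\label{window}
Let $\varphi_1,\dots,\varphi_q$ be holomorphic germs at $0\in V^2$. Assume that for every large integer $\tau$, some nontrivial linear combination of them vanishes at all $(t_j,t_l)$ with $\tau\le j,l\le2\tau$. Then some nontrivial linear combination is $\equiv0$.
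\end{lemma}
\begin{proof}
Suppose not. By Lemma \ref{zero}, there are $q$ pairs $(j_b,l_b)$, with entries as large as we wish, such that $\det(\varphi_i(t_{j_b},t_{l_b}))_{i,b}\neq0$. If the entries are large enough, the function
\[\varphi(t,t')=\det\bigl(\varphi_i(t\circ t_{j_b},t'\circ t_{l_b})\bigr)_{i,b}\]
is holomorphic on a polydisc centered at $0$ and containing $(t_0,t_0)\in S^2$. It is nonzero at that point, so $\varphi\not\equiv0$. By Lemma \ref{zero} again, there is $i\ge0$ such that $\varphi(t_\tau,t_{\tau+i})\ne0$ for arbitrarily large $\tau$. This contradicts the assumption.
\end{proof}

\subsection{The algebraic relations}
\begin{lemma}\label{aux}
Assume \emph{(H1)} or \emph{(H2)}. There is $\delta$, independent of $a$ and $w$, with the following property. There are polynomials $A_0,\dots,A_\delta$ on $V^2$ of degree at most $\delta$, not all zero on $S^2$, such that $\sum_iA_i\Phi^i\equiv0$.
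\end{lemma}
\begin{proof}
Under (H1), the right-hand side of \eqref{Phi} is $1$. So $\Phi-1\equiv0$ by Lemma \ref{zero}.

Assume (H2). Let $H(\delta)$ be the dimension of the space of polynomial functions of degree at most $\delta$ on $S^2$. It is comparable to $\delta^{\dim S^2}$. Choose a basis of this space made of monomials. Let $\varphi_1,\dots,\varphi_q$ be the products of these monomials with $1,\Phi,\dots,\Phi^\delta$, so that $q=(\delta+1)H(\delta)$. We check the assumption of Lemma \ref{window} for a suitable $\delta$. Consider
\[\varphi=\sum_i c_i\varphi_i,\qquad c_i\in\Z,\quad|c_i|\le e^{\delta\tau},\]
and let $\tau\le j,l\le2\tau$.

\emph{Lower bound.} The periodic points of $F$ have bounded Weil height, since $F$ extends to an endomorphism of $\PP^{n+1}$. By \eqref{lift} and \eqref{Phi}, the logarithmic height of $\Phi(t_j,t_l)$ is $O(\tau)$. Its degree is bounded by (H2), because $\det D_xf^{\circ(j+l)}$ is a power of $\rho(x)$. The coordinates of $t_j$ and $t_l$ lie in a fixed number field and have height $O(\tau)$. None of these bounds depends on $a$ or $w$. So for large $\tau$ the number $\varphi(t_j,t_l)$ has bounded degree and height $O(\delta\tau)$.

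A nonzero algebraic number of degree at most $D$ and logarithmic height $h$ has modulus at least $e^{-Dh}$ (Liouville's inequality, see \cite[Chapter 3]{Wa}). Hence there is $C_1$, independent of $a$, $w$ and $\delta$, such that for large $\tau$
\begin{equation}\label{liouville}
\varphi(t_j,t_l)=0\qquad\text{or}\qquad|\varphi(t_j,t_l)|\ge e^{-C_1\delta\tau}.
\end{equation}

\emph{Upper bound.} Fix an integer $K$ with $cK>C_1+1$, and put $T=K\delta$. By the growth of $H$, we can fix $\delta$ so large that
\[\delta q>2(\delta+T)H(T).\]
This choice does not depend on $a$ or $w$. Send $\varphi$ to the restriction to $S^2$ of its Taylor polynomial of degree $T$. The target has real dimension $2H(T)$, and the image has norm $O(e^{\delta\tau})$. So all the images are covered by $O(e^{2(\delta+T)H(T)\tau})$ sets of diameter $e^{-T\tau}$. There are at least $e^{\delta q\tau}$ integer vectors with $0\le c_i\le e^{\delta\tau}$. For large $\tau$, two of them have their images in the same set. Let $\varphi$ correspond to their difference. Adding the Taylor remainder, we get
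\[|\varphi(t_j,t_l)|=O(e^{-T\tau})+O(e^{\delta\tau-cT\tau})=o(e^{-C_1\delta\tau}).\]
By \eqref{liouville}, $\varphi(t_j,t_l)=0$ whenever $\tau\le j,l\le2\tau$. Lemma \ref{window} concludes the proof.
\end{proof}

\begin{proposition}\label{algebraic}
Assume \emph{(H1)} or \emph{(H2)}. There is $\delta'$ with the following property. Whenever $a\in\W$ and $\psi_a$ extends holomorphically to $B$, there are finitely many polynomials $R_i$ on $\C^{2n}$ of degree at most $\delta'$, not all zero on $M$, such that
\[\sum_iR_i\,h_a^i=0\qquad\text{on }M\cap(B\times B).\]
\end{proposition}
\begin{proof}
For $z\in\C^{2n}$, put $y_z(s)=h_a(s\cdot z)$. The coefficient of $s^j$ in this series is a polynomial in $z$ of degree at most $j$.

First let $w\in\W$, and take the $A_i$ from Lemma \ref{aux}. Since $S^2$ is irreducible, the pairs $(t,t')$ at which some $A_i$ is nonzero are dense in $S^2$ for the usual topology. For such a pair,
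\[\sum_iA_i(s\cdot t,s'\cdot t')Y^i\]
is a nonzero polynomial in $(s,s',Y)$ of bounded degree. It vanishes at $Y=\Phi(s\cdot t,s'\cdot t')$ for small $s,s'$. Normalize it, let $(t,t')$ tend to $(\mathrm{Id},\mathrm{Id})$, and take a limit. Then divide by the largest possible power of $s'$ and set $s'=0$. By \eqref{Phi0}, we obtain a nonzero polynomial $R(s,Y)$ with $R(s,y_{\bw}(s))=0$. Its degree is at most a constant $\delta_1$ independent of $a$ and $w$.

The condition $R(s,y_z(s))=0$, for $\deg R\le\delta_1$, is an infinite linear system in the coefficients of $R$. The equation given by $s^j$ has coefficients that are polynomials in $z$ of degree at most $j$. The existence of a nonzero solution is a Zariski closed condition on $z$, so it holds for all $z\in M$.

Thus for $z\in M$ the graph of $y_z$ lies in an irreducible plane curve of degree at most $\delta_1$. By B\'ezout's theorem, the equations with $j\le\delta_1^2$ imply all the others. Apply Cramer's rule to this finite system over the function field of $M$. We get a polynomial $R(z,s,Y)$, of degree bounded in terms of $\delta_1$ and not identically zero on $M\times\C^2$, such that $R(z,s,y_z(s))=0$ for all $z\in M$.

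If $z\in B\times B$, then $y_z$ is holomorphic near the closed unit disc. Expand $R$ in powers of $s-1$. The first coefficient that is not identically zero on $M\times\C$ gives the relation.
\end{proof}

\section{Ramification along the post-critical set}
\begin{proposition}\label{descent}
Assume \emph{(H1)} or \emph{(H2)}. Suppose that an irreducible hypersurface $D\not\subset\E$ has two indices $e_1<e_2$, and put $r=e_2/e_1$. Then $r<2$, and some irreducible hypersurface $D'\not\subset\E$ has two indices with ratio $1/(2-r)$.
\end{proposition}

Let $\beta>0$ be the probability of ramification $e_1$ at a general point of $D$. We make the choices of Section \ref{setup} with $\varepsilon=\beta/2$, and we take $M$ and $\delta'$ from Section 3. Let $M^\circ$ be the set of smooth points of $M$ at which both projections to $\C^n$ are submersions. It is a nonempty Zariski open subset of $M$. On it we consider the maps
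\[\pi_1(z,z')=P(z),\qquad\pi_2(z,z')=P(\bar z').\]

\subsection{Choice of the endpoints}
Let $\sigma$ be the dimension of the space of polynomial functions of degree at most $2\delta'$ on $M$. Fix an integer $I\ge2\sigma/\beta$ and a general point $y\in D$. By Lemma \ref{dense}, the points $(z,z')\in M^\circ$ with $P(z)=y$ and $\deg_zP=e_2$ are Zariski dense in $M$. Since $M$ is irreducible, we can choose successively such points $b_1,\dots,b_I$ so that
\begin{equation}\label{position}
\text{no nonzero function in that space vanishes at $\sigma$ of the points $b_i$.}
\end{equation}
This property is stable under small perturbations.

Near $b_i$, the set $\Sigma_i=\pi_1^{-1}(D)$ is a smooth hypersurface of $M^\circ$. We move $b_i$ slightly inside $\Sigma_i$ so that $\pi_1(b_i)$ is still general in $D$ and one of the following holds.
\begin{itemize}
\item[(i)] The point $\pi_2(b_i)$ is outside $PC(f)$.
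\item[(ii)] The point $\pi_2(b_i)$ is general in an irreducible hypersurface $D_i\not\subset\E$, and $\Sigma_i=\pi_2^{-1}(D_i)$ near $b_i$.
\end{itemize}
Indeed, $PC(f)$ is a countable union of irreducible hypersurfaces. If none of them contains $\pi_2(\Sigma_i)$, Baire's theorem gives (i). Otherwise let $D_i$ be one that does. Preimages under $\pi_1$ and $\pi_2$ of sets of codimension two have codimension at least two. So Baire's theorem gives a point of $\Sigma_i$ whose two images are general. Near such a point $\pi_2^{-1}(D_i)$ is a smooth hypersurface containing $\Sigma_i$, which gives (ii).

\subsection{Choice of the paths}
Let $M'\subset M^\circ$ be the set where $\pi_1$ and $\pi_2$ are submersions. It is the complement of a proper analytic subset, hence connected. The functions $u\circ\pi_1$ and $u\circ\pi_2$, with $u$ defined after \eqref{area}, are locally integrable on $M'$. Since $0\in M$, there is $b_0\in M'\cap(B\times B)$ whose two images are outside $PC(f)$.

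For $1\le i\le I$, we join $b_0$ to $b_i$ by a smooth path $\gamma_i:[0,1]\to M^\circ$ such that:
\begin{itemize}
\item $\gamma_i$ is transverse to $\Sigma_i$ at time $1$;
\item the paths $\pi_1\circ\gamma_i$ and $\pi_2\circ\gamma_i$ avoid $PC(f)$ on $[0,1)$;
\item $u$ is integrable along these two paths on every compact subinterval of $(0,1)$.
\end{itemize}
To find it, start from a path that lies in $M'$ for $t<1$ and has the first property. Embed it in a family of such paths whose evaluation map is a submersion for $0<t<1$. By the theorems of Sard and Fubini, almost every member has the other two properties.

Let $\eta$ be one of the $2I$ projected paths. A backward orbit of $\eta(0)$ determines lifts $\eta_j$ of $\eta$ by $f^{\circ j}$, which extend continuously to $t=1$. The resulting map
\[\Orb_{\eta(0)}\to\Orb_{\eta(1)},\qquad(\eta_j(0))\mapsto(\eta_j(1)),\]
preserves the probability measures. In particular, one sequence $(g_j)\in\G(U)$ determines lifts of all $2I$ paths.

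\begin{lemma}\label{paths}
For almost every $(g_j)\in\G(U)$, there are arbitrarily large $j$ such that $g_j(P(B))$ and all $2I$ lifts $\eta_j([0,1])$ are contained in $P(B)$.
\end{lemma}
\begin{proof}
On a compact subinterval of $(0,1)$, the expected sum over $j$ of the lengths of $\eta_j$ is at most $\int u(\eta)\|\eta'\|\,dt<\infty$. So almost surely these lengths tend to $0$ on every such subinterval. Near $t=0$, the diameters tend to $0$ by Lemma \ref{shrink}. Near $t=1$, they tend to $0$ by Lemma \ref{typical}(b), applied to $(\eta_j(1))$. Hence the union of $g_j(P(B))$ and the $2I$ lifts, which is connected, has diameter tending to $0$. By Lemma \ref{typical}(a), it meets every neighborhood of $p$ for infinitely many $j$.
\end{proof}

\subsection{Comparison of the orders}
\begin{proof}[Proof of Proposition \ref{descent}]
Given $(g_j)\in\G(U)$, call $i$ \emph{good} if the endpoints of the lifts of $\pi_1\circ\gamma_i$ form a backward orbit of ramification $e_1$. Each $i$ is good on a subset of $\G(U)$ of measure at least $\beta-\varepsilon=\beta/2$. Since $I\beta/2\ge\sigma$, there is a set of positive measure on which at least $\sigma$ values of $i$ are good.

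Choose $(g_j)$ in this set such that Lemma \ref{paths} applies and the ramification of each of the $2I$ endpoint orbits is an index. Take $j$ as in that lemma, so large that all $2I$ local degrees have reached their final values. Put
\begin{equation}\label{psi}
\psi=N^j\circ P_B^{-1}\circ g_j\circ P.
\end{equation}
This map is holomorphic on $B$ and satisfies $P\circ\psi=P$. So it equals $\psi_a$ for $a=\psi(0)\in\W$.

Apply Proposition \ref{algebraic}. Let $R_-$ and $R_+$ be the first and the last coefficient of the relation that are not identically zero on $M$. By \eqref{position}, there is a good $i$ with $R_-(b_i)R_+(b_i)\ne0$. Write $\gamma_i(t)=(z(t),z'(t))$.

The lifted paths stay in $P(B)$. So formula \eqref{psi} continues $\psi$ along $z(t)$ and along $\overline{z'(t)}$ for $t<1$. Call the two continuations $\psi_1$ and $\psi_2$. They continue $h_a$ along $\gamma_i$, with the nonzero value
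\[h(t)=J\psi_1(z(t))\;\overline{J\psi_2\bigl(\overline{z'(t)}\bigr)}.\]
The algebraic relation persists, because $\gamma_i$ lies in the smooth part of $M$. Its extreme coefficients do not vanish at $b_i$. Therefore
\begin{equation}\label{bounded}
|h(t)|\asymp1\qquad\text{as }t\to1.
\end{equation}

We now compute the size of each factor. Near $z(1)$, the map $P$ reads $(z_1^{e_2},z_2,\dots,z_n)$, and the path $z(t)$ is transverse to $P^{-1}(D)$. So the Jacobian of $P$ has size $(1-t)^{e_2-1}$, and the distance from $P(z(t))$ to $D$ has size $(1-t)^{e_2}$. At the end of the lifted path, $f^{\circ j}$ reads $(z_1^{e_1},z_2,\dots,z_n)$. So its Jacobian along that path has size $(1-t)^{e_2(1-1/e_1)}$. By \eqref{psi},
\[|J\psi_1(z(t))|\asymp(1-t)^{r-1}.\]

In case (i), $|J\psi_2|\asymp1$, which contradicts \eqref{bounded} since $r>1$. So we are in case (ii). Let $e'$ be the local degree of $P$ at $\overline{z'(1)}$, and let $e''$ be the local degree of $f^{\circ j}$ at the end of the lift of $\pi_2\circ\gamma_i$. Both are indices of $D_i$: the first by Lemma \ref{dense}, the second by the choice of $(g_j)$ and $j$. The same computation gives
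\[\bigl|J\psi_2\bigl(\overline{z'(t)}\bigr)\bigr|\asymp(1-t)^{e'/e''-1}.\]
By \eqref{bounded}, $r+e'/e''=2$. Thus $r<2$ and $e''/e'=1/(2-r)$.
\end{proof}

\subsection{End of the proof of Theorem \ref{main}}
If $1<r<2$ and $r'=1/(2-r)$, then $r'>1$ and
\[\frac1{r'-1}=\frac1{r-1}-1.\]
Suppose that some hypersurface had two indices. Repeated use of Proposition \ref{descent} would give an infinite sequence of positive numbers decreasing by $1$ at each step, which is absurd.

So each irreducible hypersurface $D\not\subset\E$ has a single index, which we call $\nu(D)$. By Theorem \ref{known}(c), $\nu(D)=1$ unless $D\subset Z_{1/2}$. Put $\nu(D)=\infty$ for $D\subset\E$.

It remains to check \eqref{parabolic} for the original map $f$. It is clear for $D\subset\E$. Otherwise, choose a general point $x\in D$ such that $f(x)$ is general in $f(D)$. A backward orbit of $f(x)$ passes through $x$ with positive probability, and its ramification is then almost surely $\deg_Df\cdot\nu(D)$. This proves \eqref{parabolic}. \qed

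\section{Periodic cycles of endomorphisms with parabolic orbifold}
Assume that $f$ has a parabolic orbifold, and put $\Delta=\sum_D(1-1/\nu(D))D$. Relation \eqref{parabolic} says that $f^*\Delta-\Delta$ is the ramification divisor of $f$, which has degree $(n+1)(d-1)$. So $\deg\Delta=n+1$.

The support of $\Delta$ therefore has degree at most $2(n+1)$, and the sum of $\deg D/\nu(D)$ over its components is an integer. An integer can be written in only finitely many ways as a sum of a bounded number of unit fractions. Hence $q\Delta$ has integer coefficients for some $q$ depending only on $n$. If $Q$ is an equation of $q\Delta$, then
\begin{equation}\label{form}
Q\circ F=c_0\,(\det DF)^q\,Q,\qquad c_0\ne0,\quad Q\neq0,\quad\deg Q=q(n+1).
\end{equation}
In other words, $f$ preserves a meromorphic pluricanonical form up to a constant.

For a lift $\tilde z$ of $z$, we have $\Jac f(z)=d^{-1}|\det DF(\tilde z)|\,\|\tilde z\|^{n+1}/\|F(\tilde z)\|^{n+1}$. So any identity \eqref{form} gives condition (b) of Theorem \ref{B}, with
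\[\chi(z)=\tfrac1q\log|Q(\tilde z)|-(n+1)\log\|\tilde z\|.\]

\subsection{Proof of Theorem \ref{B}}
We have just shown (c)$\Rightarrow$(b), and (a)$\Rightarrow$(c) is Theorem \ref{main}. We prove (b)$\Rightarrow$(a) by the classical argument of Liv\v sic.

Choose balls $U'\Subset U$ meeting $\J$ such that $\G(U)$ has positive measure. Endow $U'$ with the restriction of $\mu$. Since $f^*\mu=d^n\mu$, the image of the measure on $U'\times\G(U)$ under $(z,(g_i))\mapsto g_j(z)$ is at most $\mu$. As $\log\Jac f\in L^1(\mu)$, the Borel--Cantelli lemma gives $\log\Jac f(g_j(z))=o(j)$ almost everywhere. The function $\Jac f$ is Lipschitz. So by Lemma \ref{shrink}, for almost every $(z,(g_i))$ the sums
\[s_j(z')=\sum_{i=1}^j\bigl(\log\Jac f(g_i(z'))-\log\Jac f(g_i(z))\bigr)\]
converge uniformly for $z'\in U'$. By (b), almost everywhere on $U'\times U'\times\G(U)$,
\[\chi(z')-\chi(z)=s_j(z')+\chi(g_j(z'))-\chi(g_j(z)).\]
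By Lusin's theorem and Lemma \ref{shrink}, the last difference tends to $0$ in measure. Hence $\chi$ agrees $\mu$-almost everywhere on $U'$ with a continuous function $\chi_0$.

Let $x\in U'\cap\J$ be repelling of period $m$. The identity $\log\Jac f^{\circ m}=mL+\chi_0\circ f^{\circ m}-\chi_0$ holds $\mu$-almost everywhere near $x$. By continuity it holds at $x$, so $|\rho(x)|=e^{mL}$. \qed

\subsection{Proof of Theorem \ref{C}}
We use Section \ref{setup} with $\Omega=X$, and first write $f$ for the iterate chosen there. The set $\E$ consists of critical values, since the fiber over a generic point of any of its components has fewer than $d^n$ points. So $X\cap\E=\emptyset$. By Theorem \ref{known}(b), $P$ maps the connected set $Y=P^{-1}(X)$ onto $X$. It is a local biholomorphism on $Y$.

\emph{The group.} Let $\psi$ be a holomorphic germ at a point of $Y$ with $P\circ\psi=P$. The germ $\varphi_j=P\circ N^{-j}\circ\psi$ satisfies $f^{\circ j}\circ\varphi_j=P$. It continues along every path in $Y$, because $f^{\circ j}$ is a covering over $X$.

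Let $D$ be a component of $\Delta$ that meets $P(\C^n)$. Since $P(B)\subset X$, relation \eqref{parabolic} shows that $P$ has local degree $\nu(D)$ over general points of $D$. It also shows that the local degrees of $f^{\circ j}$ over such points divide $\nu(D)$. So $\varphi_j$ has no monodromy around the components of $\C^n\setminus Y$. It is therefore single-valued on $Y$. Since $f^{\circ j}$ is finite, it extends to $\C^n$ by Riemann's theorem.

By Theorem \ref{known}(d), the sequence $(\varphi_j)$ is normal. It tends to $p$ on an open set, hence locally uniformly on $\C^n$. Thus $N^j\circ P_B^{-1}\circ\varphi_j$ extends $\psi$ to any given ball when $j$ is large. The same applies to $\psi^{-1}$, so $\psi$ is an automorphism of $\C^n$. It follows that
\[\Gamma=\{\gamma\in\operatorname{Aut}(\C^n):P\circ\gamma=P\}\]
acts freely and transitively on the fibers of $P:Y\to X$. So this map is a Galois covering. The group $\Gamma$ is a quotient of $\pi_1(X)$, hence finitely generated. It satisfies $N\Gamma N^{-1}\subset\Gamma$.

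\emph{Growth.} For $\gamma\in\Gamma$ and $j\ge0$, the map $\varphi=P\circ N^{-j}\gamma N^j$ satisfies $f^{\circ j}\circ\varphi=f^{\circ j}\circ P$. Fix a lift $\tilde P:\C^n\to\C^{n+1}\setminus\{0\}$ of $P$. There is a lift $\tilde\varphi$ of $\varphi$ with $F^{\circ j}\circ\tilde\varphi=F^{\circ j}\circ\tilde P$. The functions $d^{-j}\log\|F^{\circ j}(x)\|-\log\|x\|$ are uniformly bounded, so $\|\tilde\varphi\|\asymp\|\tilde P\|$ uniformly in $\gamma$ and $j$. Hence the maps $\varphi$ are equicontinuous near $0$. There is thus a ball $B_0\subset B$ centered at $0$ such that
\begin{equation}\label{growth}
\gamma(0)\in N^j(B_0)\quad\Longrightarrow\quad\gamma(N^j(B_0))\subset N^j(B).
\end{equation}

Let $\Gamma_j=\{\gamma:\gamma(0)\in N^j(B_0)\}$. It has at most $d^{nj}$ elements, since the points $P(N^{-j}\gamma(0))$ are distinct preimages of $p$. Choose $l$ with $N^{-l}(B)\subset B_0$. Then $\Gamma_j\Gamma_j\subset\Gamma_{j+l}$ by \eqref{growth}. A finite symmetric generating set lies in some $\Gamma_{j_0}$, so the words of length at most $2^i$ lie in $\Gamma_{j_0+il}$. Thus $\Gamma$ has polynomial growth. By Gromov's theorem \cite{Gr}, it is virtually nilpotent.

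Fix $\gamma\in\Gamma$ and $\theta>0$. For large $j$, the set $N^j(B_0)$ contains the polydisc of radii $|\lambda_i|^{(1-\theta)j}$, and $N^j(B)$ lies in the polydisc of radii $|\lambda_i|^{(1+\theta)j}$. By \eqref{growth} and Cauchy's inequalities, the $i$-th component of $\gamma$ contains only monomials $z^\alpha$ with $|\lambda^\alpha|\le|\lambda_i|$. So $\gamma$ is a polynomial map of bounded degree.

\emph{Eigenvalues.} Group the coordinates according to $|\lambda_i|$. The differential of every element of $\langle\Gamma,N\rangle$ is then block triangular with constant diagonal blocks. These blocks define a homomorphism $\ell:\langle\Gamma,N\rangle\to\mathrm{GL}_n(\C)$.

The matrix $\ell(N)$ normalizes the Zariski closure of $\ell(\Gamma)$, which is virtually nilpotent. So the image of $\ell$ is finitely generated and virtually solvable. By the Lie--Kolchin theorem, it has a triangularizable subgroup of finite index. Hence the eigenvalues of all its elements lie in a finitely generated subgroup of $\C^*$.

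If $P(z)\in X$ is fixed by $f^{\circ j}$, then $N^j(z)=\gamma(z)$ for some $\gamma\in\Gamma$. The eigenvalues of $f^{\circ j}$ at this point are those of $\ell(\gamma^{-1}N^j)$. Returning to the original map only adds roots of bounded order. So the eigenvalues along cycles in $X$ generate a finitely generated subgroup of $\C^*$.

It remains to see that each such eigenvalue $\lambda$ is algebraic. Le's theorem \cite{Le22} states that the eigenvalues of a PCA map along cycles outside its post-critical set have modulus greater than $1$. It applies to the conjugate of $f$ by any field automorphism of $\C$. So all conjugates of $\lambda$ have modulus greater than $1$, which is impossible for a transcendental number. \qed

\subsection{Proof of Theorem \ref{A}}
The implication (a)$\Rightarrow$(b) is clear, and (c)$\Rightarrow$(a) is part of Theorem \ref{C}. Assume (b). Let $K$ be the field, let $\delta$ be the bound on the degrees, and let $Z$ be a hypersurface containing the excluded set.

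Choose a finitely generated normal $\Q$-algebra $R\subset\C$ whose fraction field contains $K$. We require that $f$ defines a morphism over $R$, and that $Z$ has an equation over $R$ with an invertible coefficient.

For each $m$, the scheme of fixed points of $f^{\circ m}$ is projective over $R$ with finite fibers, hence finite over $R$. It is locally defined by $n$ equations, so each of its irreducible components dominates $\operatorname{Spec}R$. On a component not contained in $Z$, the regular function $\det Df^{\circ m}$ is integral over $R$ and has degree at most $\delta$ over the fraction field. Since $R$ is normal, it satisfies a monic equation of degree at most $\delta$ with coefficients in $R$.

Let $f_t$ be the specialization of $f$ at a closed point $t$ of $\operatorname{Spec}R$. It is defined over a number field. By the previous paragraph, the numbers $\rho(z)$ for $f_t$ have bounded degree over $\Q$ for $z$ outside a hypersurface. So do their moduli. By Theorem \ref{main}, $f_t$ has a parabolic orbifold, and therefore satisfies an identity \eqref{form}.

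Since $q$ depends only on $n$, the existence of such an identity is a constructible condition on $\operatorname{Spec}R$, by Chevalley's theorem. It holds at all closed points, hence at the generic point. So $f$ satisfies \eqref{form}, and thus condition (b) of Theorem \ref{B}. By that theorem, $f$ has a parabolic orbifold. \qed

\end{document}
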